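\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{geometry,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rems*}{Remarks}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Prob}{Prob}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}

\begin{document}
\title{Random triangle complexes:\\ walks, torsion and the Cohen--Lenstra law}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
When triangles are added at random to a complete graph, the first homology goes through a short burst of torsion. Kahle, Lutz, Newman and Parsons conjectured that every Sylow subgroup of the largest torsion group is asymptotically Cohen--Lenstra distributed. We prove this for all odd primes.

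At the prime $2$ the conjecture is false, and we find the correct limit. The correction comes from short closed walks on oriented edges which return with their orientation reversed. Their number is asymptotically Poisson, with an explicit mean of about $0.0013$.
\end{abstract}
\tableofcontents

\section{Introduction}

The homology of a graph is free, so torsion is a feature of random complexes which has no counterpart in random graphs. In the Linial--Meshulam process \cite{LM} one starts from the complete graph on $n$ vertices and adds the triangles in a uniformly random order. Denote by $Y(m)$ the complex with $m$ triangles. Around $m=c_*n^2/6$, where $c_*\approx2.7538$, large real $2$-cycles emerge \cite{LP16}. Experiments show that at about the same moment $H_1(Y(m);\Z)$ acquires a huge torsion subgroup, and loses it a few steps later \cite{LuP,KLNP}.

Let $LT(n)$ be the largest torsion subgroup seen during the process (the first one, in case of a tie). Kahle, Lutz, Newman and Parsons \cite{KLNP} conjectured that for every prime $q$ its Sylow $q$-subgroup $LT(n)_q$ satisfies
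\begin{equation}\label{eq:CL}
\lim_{n\to\infty}\Prob\left(LT(n)_q\cong\Gamma\right)=\frac{\prod_{i\ge1}(1-q^{-i})}{|\mathrm{Aut}\,\Gamma|}
\end{equation}
for every finite abelian $q$-group $\Gamma$. This is the \emph{Cohen--Lenstra law}. Laws of this type are known for matrices with independent entries \cite{FW,Wood} and for Laplacians of random regular graphs \cite{Mes20}. For determinantal hypertrees, a different model of random complexes, M\'esz\'aros showed that the law fails at the prime $2$ \cite{Mes24}. As far as we know, \eqref{eq:CL} had not been decided for any prime.

Here we decide it for all primes. We build on two objects from the work of Parzanchevski and Rosenthal \cite{PR}. One is the walk on oriented edges, which detects homology by distinguishing a return to an edge from a return to its reverse. The other is the arboreal complex, used as a local limit of finite ones. In \S\ref{sub:example} we show on an example how the walk produces torsion, and \S\ref{sub:summary} states the result and outlines the proof.

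\subsection{Example - a M\"obius band}\label{sub:example}

In the \emph{edge walk} of \cite{PR}, an oriented edge $[a,b]$ may move to $[a,v]$ or to $[v,b]$ whenever $abv$ is a triangle of the complex. Consider the five triangles $134,124,245,235,135$, which form a M\"obius band. They support the walk
\[
[1,3]\to[1,4]\to[2,4]\to[2,5]\to[3,5]\to[3,1],
\]
which ends at the reverse of its first edge.

Suppose that the band lies in a larger complex, that its five inner edges lie in no other triangle, and that the edges of its rim have been contracted. Each triangle then identifies two consecutive edges of the walk, so that $x=[1,3]$ is subject to the single relation $x=-x$. The band contributes $\Z/2$.

In the random process, the torsion burst is the moment at which a dense subgraph becomes homologically trivial. The collapse of this subgraph behaves like a uniformly random matrix. The bands whose rims lie in it contribute the additional factors $\Z/2$.

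\subsection{Summary of results}\label{sub:summary}

For $c\ge2.5$ the equation $a=1-e^{-ca^2}$ has three roots in $[0,1]$. The largest, $\alpha=\alpha(c)$, is continuous and increasing in $c$, and satisfies $2c\alpha(1-\alpha)<1$. Put
\[
\Phi_c(a)=ca^2-\tfrac23ca^3-1+e^{-ca^2}.
\]
The function $\Phi_c(\alpha(c))$ has derivative $\alpha^3/3$, and $c_*$ is its unique zero. Define
\begin{equation}\label{eq:mu}
\mu=\sum_{\ell\ge5}\frac{2^{\ell}-2\ell(\ell-2)}{4\ell}\Big(c_*\alpha(c_*)\big(1-\alpha(c_*)\big)\Big)^{\ell}\approx0.0013 .
\end{equation}
Let $T$ be the first time at which there is a rational $2$-cycle that is not a combination of boundaries of tetrahedra in the complex.

\begin{thm}\label{thm:main}
With probability tending to one, $LT(n)\cong\Tor H_1(Y(T-1);\Z)$. For any finite set of primes $q$, the groups $LT(n)_q$ converge jointly in law to independent groups, and:
\begin{enumerate}
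\item For odd $q$ the limit is the Cohen--Lenstra law \eqref{eq:CL}.
\item For $q=2$ it is the limit law, as $A\to\infty$, of $\coker(D_M\Xi)$. Here $\Xi$ is a Haar random $A\times A$ matrix over the $2$-adic integers, $M$ is an independent Poisson variable of mean $\mu$, and $D_M$ is diagonal with $\min(M,A)$ entries $2$ and all other diagonal entries $1$. In particular
\[
\lim_{n\to\infty}\Prob\left(|LT(n)|\text{ is odd}\right)=e^{-\mu}\prod_{i\ge1}(1-2^{-i}),
\]
so that \eqref{eq:CL} fails for $q=2$.
\end{enumerate}
\end{thm}

In \S\ref{sec:walk} we use the edge walk to determine which small configurations carry torsion. In \S\ref{sec:sparse} we show that cocycles of small density live on such configurations. Section \ref{sec:dichotomy} proves a dichotomy: near $c_*$, \emph{every} cocycle either has small density, or is equidistributed on the triangles which may be added next. In \S\ref{sec:burst} these facts reduce the last steps before time $T$ to a Haar random matrix.

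\begin{rems*}\leavevmode
\begin{enumerate}
\item The probability in (2) differs from the conjectured one by about $0.0004$, which is below the resolution of the experiments in \cite{KLNP}.
\item Several tools are adapted from earlier work. Relative torsion is related to total unimodularity and M\"obius complexes in \cite{DHK}, and small configurations are responsible for the result of \cite{Mes24}. Giant components of links are used in \cite{LuP}. The recursion in \S\ref{sub:conduct} is a discretized form of the one for spectral measures in \cite{BLS,LP16}, and its relation to matchings is familiar from \cite{Lel}. The count in \S\ref{sub:count} is in the spirit of the entropy inequalities of \cite{BS}, and of the graphon count of cocycles in \cite{Mes25}.
\end{enumerate}
\end{rems*}

\section{The edge walk and torsion}\label{sec:walk}

All complexes have a complete $1$-skeleton, and are identified with their sets of triangles, called \emph{faces}. Homology is integral unless stated otherwise. A \emph{cocycle} is an antisymmetric function $\varphi$ on oriented edges, with values in an abelian group, such that $\delta\varphi(abv)=\varphi(ab)+\varphi(bv)+\varphi(va)$ vanishes on faces. Every homomorphism defined on $H_1$ is represented by a cocycle.

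\subsection{Cores and anchored edges}

The \emph{core} of $Y$ is the largest set of faces in which no edge lies in exactly one face. It is reached by repeatedly collapsing a face through an edge which lies in no other face. Thus it supports all $2$-cycles, and $H_1(Y)$ is the direct sum of the homology of the core and a free group. The edges of core faces form the \emph{core graph} $G=G(Y)$.

Put $E_0=G$, and let $E_{i+1}$ be obtained from $E_i$ by adding the third edge of every face with two edges in $E_i$. The edges of $E=E(Y)=\bigcup E_i$ are called \emph{anchored}. For $e\in E_{i+1}\setminus E_i$ choose a face which added it, its \emph{generating face}. The two other edges of this face are the \emph{parents} of $e$. The core, together with the generating faces of $e$ and of its ancestors, is the \emph{anchor} of $e$. It covers $e$, and covers no other edge exactly once.

\begin{lem}\label{lem:core}
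Let $S$ be a set of triangles of the graph $E(Y)$ which are not in $Y$. The core of $Y\cup S$ is the union of the core of $Y$, the set $S$, and the anchors of the edges of $S$.
\end{lem}
\begin{proof}
This union covers no edge exactly once, so it lies in the core. For the same reason, a non-generating face of $Y$ with all edges in $E$ lies in the core of $Y$. The faces with an edge outside $E$ can all be collapsed through such edges, since otherwise the remaining ones and the anchors of their anchored edges would lie in the core of $Y$. These collapses are still possible in $Y\cup S$. The generating faces outside the union can then be collapsed, starting from the last round.
\end{proof}

\subsection{Clusters}

\begin{defn}
A \emph{cluster} $(U,F)$ consists of a set of edges $U$ and a set of triangles $F$, each having at least two edges in $U$, whose incidence graph is connected. Its \emph{group} is $Q(U,F)=\Z^U/\langle\partial\tau|_U:\tau\in F\rangle$. Its \emph{defect} is $|F|+2$ minus the number of its vertices. It is a \emph{core cluster} of $Y$ if $U\subseteq G(Y)$ and $F$ is the set of all core faces containing an edge of $U$.
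\end{defn}

If the triangles of a cluster are attached one at a time along existing edges, the defect counts those which bring no new vertex. Hence it can only increase when a cluster is enlarged. A simple cycle of the incidence graph is \emph{reversing} if the edge walk along it ends at the reverse of its first edge.

Let $\ell$ vertices be numbered by $\Z/\ell$. Consider a walk $[a_i,b_i]$ of $\ell$ steps, each increasing one coordinate by one, with $[a_\ell,b_\ell]=[b_0,a_0]$. If all the gaps $b_i-a_i$ lie in $\{2,\ldots,\ell-2\}$, the cluster formed by its edges and triangles is called a \emph{band}. The edges $\{k,k+1\}$ form its \emph{rim}. As in \S\ref{sub:example}, the group of a band is $\Z/2$.

\begin{prop}\label{prop:band}
A cluster of defect at most one has a torsion-free group. So does a core cluster of defect two, unless it is a band. The number of bands on $\ell\ge5$ given vertices is $\ell!\,(2^\ell-2\ell(\ell-2))/4\ell$, and there are none for $\ell<5$.
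\end{prop}
\begin{proof}
Orient the edges and triangles arbitrarily. A triangle on a cycle of the incidence graph contributes two entries of the boundary matrix. Their sum is $0$ if the step of the walk respects the chosen orientations, and $\pm2$ otherwise. Thus the entries along a non-reversing cycle sum to $0$ modulo $4$.

By Camion's theorem \cite{Cam}, a $\{0,\pm1\}$-matrix is totally unimodular if every square submatrix with even row and column sums has total sum divisible by $4$. The support of such a submatrix splits into cycles. Therefore torsion in $Q(U,F)$ requires a reversing cycle, say with $\ell$ triangles. No vertex lies on all its edges, since such a vertex would remain the origin or the terminus throughout. Every vertex of the cycle therefore enters the walk at some step. There are at most $\ell$ vertices, and the defect is at least two.

Now take a core cluster of defect two containing this cycle. Every further triangle brings a new vertex. The last one attached would have an edge of $U$ lying in no other core face, so there are no further triangles. Moreover, every vertex enters the walk exactly once. Going twice around the cycle, the first coordinate therefore visits every vertex once. Number the vertices by $\Z/\ell$ in this order. The second coordinate is the first one delayed by $\ell$ steps, so every step increases one coordinate by one. Each edge $\{k,k+1\}$ is the third edge of exactly one step, so $U$ consists of the edges of the walk.

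If the cluster is not a band, we may assume that the walk starts at $[0,1]$. It then moves its second coordinate to some $b$, steps from $[0,b]$ to $[1,b]$, and continues to $[1,0]$. Since the triangles are distinct, $b\neq2,\ell-1$, and $01b$ is the only triangle with three edges in $U$. The others give $[0,b]=x$ and $[1,b]=-x$, where $x=[0,1]$ generates the group. The triangle $01b$ gives $x-x-x=0$, so the group is trivial.

Finally, the gaps of a band form a $\pm1$ path of length $\ell$ in $\{2,\ldots,\ell-2\}$, from some $g$ to $\ell-g$. Diagonalizing the path graph, the number of these is
\[
\sum_{k=1}^{\ell-3}(-1)^{k+1}\Big(2\cos\frac{k\pi}{\ell-2}\Big)^\ell=2^\ell-2\ell(\ell-2).
\]
Each band arises from $4\ell$ choices of a first oriented edge and a direction.
\end{proof}

\section{Sparse cocycles}\label{sec:sparse}

Give the triangles independent uniform arrival times in $[0,n]$, and let $Y_c$ consist of those which have arrived by time $c$. We write $N=\binom n2$, and ``a.a.s.'' for ``with probability tending to one''. Throughout this section $C>3$ is fixed.

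\subsection{The arboreal limit}

The local limit of $Y_c$ around an edge is the random arboreal complex $\T_c$ (see \cite{LP16}). It is grown from a root edge by attaching to every new edge a Poisson$(c)$ number of triangles, each with a new vertex.

\begin{lem}\label{lem:local}
Let $f$ be a bounded function of the $R$-neighborhood of an oriented edge, where faces may carry i.i.d.\ marks. A.a.s., for all vertex sets $V_1,V_2$, the sum of $f$ over $V_1\times V_2$ is $|V_1||V_2|\,\mathbb Ef(\T_c)+o(N)$. The analogous statement holds for ordered faces in $V_1\times V_2\times V_3$.
\end{lem}
\begin{proof}
The expectation is given by local convergence. Set $f=0$ on neighborhoods containing an edge of very large degree, which changes little in $L^1$. One face then changes the sum by $O(1)$. Conditioning on the number of faces, Azuma's inequality gives deviation probability $e^{-\Omega(N)}$, and there are only $e^{O(n)}$ choices of sets.
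\end{proof}

Every edge of $\T_c$ is \emph{$0$-deep}. An edge is \emph{$(R+1)$-deep} if some triangle attached to it has two $R$-deep new edges, and \emph{deep} if it is $R$-deep for all $R$. The probability $\alpha_R$ of being $R$-deep satisfies $\alpha_{R+1}=1-e^{-c\alpha_R^2}$, and decreases to $\alpha$.

An edge of $Y_c$ is \emph{shallow} if its $R$-neighborhood is arboreal and it is not $R$-deep there. Such an edge is not anchored. A new face attached to it is not in the core, as long as the rest of the neighborhood is unchanged. In the other direction we use the following result of Linial and Peled.

\begin{thm}[\cite{LP17}]\label{thm:LP}
For fixed $c\ge2.5$, $c\neq c_*$, the core of $Y_c$ has a.a.s.\ $(c\alpha^3/3+o(1))N$ faces and $(\alpha-c\alpha^2(1-\alpha)+o(1))N$ edges.
\end{thm}

By monotonicity this holds simultaneously for all $c\in[2.5,C]$. The number of core faces minus the number of core edges is $(\Phi_c(\alpha)+o(1))N$.

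The counts in Theorem \ref{thm:LP} match the upper bounds given by the $R$-neighborhoods as $R\to\infty$. Hence the core is determined by these neighborhoods up to a vanishing proportion of errors, and so is each $E_j$. A deep edge of $\T_c$ has exactly one triangle with two deep edges with probability $c\alpha(1-\alpha)<\frac12$. Its ancestors thus form a subcritical branching process, and the density of $E_j$ tends to $\alpha$ as $j\to\infty$. Consequently $E$ has density $\alpha+o(1)$, and the proportion of edges which are neither anchored nor shallow vanishes as $R\to\infty$. By Lemma \ref{lem:local}, the graphs $E_j$ and $E$ are quasirandom.

\subsection{Links}

The \emph{core link} of a vertex $v$ is the graph of edges $ab$ for which $vab$ is a core face.

\begin{lem}\label{lem:link}
\leavevmode
\begin{enumerate}
\item There is $i_0$ such that a.a.s.\ $E_{i_0}(Y_{2.7})$ has minimum degree at least $0.86n$.
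\item For every $\theta>0$ there are $\theta',\theta''>0$ such that a.a.s.\ the following holds for all $v$ and all $c\in[2.7,C]$. After any $\theta'n$ edges are deleted from the core link of $v$, some component misses fewer than $\theta n$ of its vertices. Any $\theta''n$ vertices meet at most $\theta'n/2$ of its edges.
\end{enumerate}
\end{lem}
\begin{proof}
Fix $c$. We first show that $E(Y_c)$ has maximum degree at most $(\alpha+o(1))n$. Choose $k=\lfloor\log^2n\rfloor$ edges at $v$, and explore their $R$-neighborhoods in turn. Abort an exploration when it finds a face whose new vertex has been seen before, or more than $\log n$ faces, and skip the at most two chosen edges in that face. Given the past, an exploration aborts with probability $o(1)$, and finds a shallow edge with probability $1-\alpha_R-o(1)$. So all $k$ edges are anchored with probability at most $(\alpha_R+o(1))^k$. Markov's inequality for the number of such $k$-sets gives the claim, for all $v$ at once.

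Next, split the vertices into blocks of size $\varepsilon n$, and let $B$ be the block of $v$. Let $\Lambda_v$ be the graph of edges $ab\in E_j(Y_c-B)$ with $vab\in Y_c$. It is obtained from a quasirandom graph by keeping each edge independently with probability $c/n$. If the quasirandom graph has density $a$, the giant component of $\Lambda_v$ has a proportion $\rho$ of its vertices, where $\rho=1-e^{-(1-\varepsilon)ca\rho}$. This holds up to any fixed error with probability $1-e^{-\Omega(n)}$ \cite{BBCR,BJR}. For small $\varepsilon$ and large $j$, $\rho$ is arbitrarily close to $\alpha$.

A component of almost this size survives the deletion of any $\theta'n$ edges, if $\theta'$ is small. Indeed (cf.\ \cite{LMc}), allowing deletions multiplies the failure probability by at most $\sum_{k\le\theta'n}\binom Nk(2c/n)^k$.

The degrees in $\Lambda_v$ are at most $\sqrt n$, so any forest in it can be cut into pieces of size $o(n)$ by deleting $o(n)$ edges. The vertices at distance more than $i$ from the $2$-core of $\Lambda_v$ span a forest, and can be cut off from the $2$-core by deleting at most $n/i$ edges. Hence, for large fixed $i$, almost $\rho n$ vertices are within distance $i$ of the $2$-core. The $2$-core gives core faces of $Y_c$, as one sees by adding anchors in $Y_c-B$. So these vertices are neighbors of $v$ in $E_{i+j}$. Since $\alpha(2.7)>0.87$, this proves (1).

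For (2), apply the above on a fine finite grid of times, and let $c'\le c$ be the grid point preceding $c$. After the deletion, $\Lambda_v$ (taken at $c'$) has a component of size almost $\alpha(c)n$, which lies in the $E(Y_c)$-neighborhood of $v$. By the degree bound it misses fewer than $\theta n$ vertices of this neighborhood. A path in $\Lambda_v$ between two vertices of the core link consists of core faces, again by adding anchors. This gives the first assertion. The second is a union bound over vertex sets in the link of $v$ in $Y_C$, which is a binomial random graph.
\end{proof}

\subsection{Counting clusters}

Fix $c^-\in[2.7,C]$, and put $c^+=c^-+\frac12$ and $\beta=e^{-0.71c^-}$. Then
\begin{equation}\label{eq:subcritical}
2c^+\beta<0.95 .
\end{equation}

\begin{lem}\label{lem:absent}
The following holds for small $\theta>0$. Let $U$ be a graph of maximum degree at most $\theta n$, and $F$ a set of triangles, at most $3\theta n$ of which contain any given edge of $U$. Consider the event that Lemma \ref{lem:link}(1) holds and that, for some $c\in[c^-,c^+]$, $U\subseteq G(Y_c)$ and $F$ is the set of core faces meeting $U$ in an edge. Its probability is at most $2\beta^{|U|}(c^+/n)^{|F|}$.
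\end{lem}
\begin{proof}
Condition on $F\subseteq Y_{c^+}$. Let $U'$ be the set of edges reachable from $U$ through at most $i_0+1$ faces of $Y_{c^+}\setminus F$. Its size is dominated by a sum of $|U|$ independent variables with a bounded exponential moment. So there is $K$, independent of $\theta$, with $\Prob(|U'|>K|U|)\le\beta^{|U|}$.

Take an outcome in the event with $|U'|\le K|U|$. A \emph{candidate} is a triangle $abv\notin F$ with $ab\in U$ and $av,bv\in E_{i_0}(Y_{2.7})\setminus U'$. Candidates are not in $Y_{c^+}$. Their number is at least $(0.72-2K\theta-3\theta)n|U|\ge0.715n|U|$.

For any set $S$ of candidates, modify the outcome by letting $S$ arrive before $c^-$. We claim that $S$ can be recovered. By Lemma \ref{lem:core} and the definition of $U'$, the core faces of $Y_c\cup S$ meeting $U$ are exactly $F\cup S$. Hence $S$ consists of those faces $\tau\notin F$ of the modified $Y_{c^-}$ which have one edge in $U$ and the two others anchored in $Y_{c^-}\setminus\{\tau\}$.

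The modifications are therefore all distinct. Their total probability is at least $(1+c^-/n)^{0.715n|U|}\ge\beta^{-|U|}$ times that of the original outcomes, and the lemma follows.
\end{proof}

We explore a core cluster breadth first from a root edge. At each edge we list its unlisted faces, and at each face its undiscovered edges in $U$. A face which contains a previously discovered edge, other than the one at which it is listed, is called \emph{closing}. An edge at which no face is listed is such an edge for some closing face, since it lies in two core faces.

The record of this exploration is a \emph{pattern}. This is a rooted plane tree with alternating edge nodes and face nodes, in which a face node may have a left child and a right child. Face nodes are \emph{ordinary} or \emph{special}, and closing faces will always be declared special. Ordinary nodes have at least one child, and the childless edge nodes are at most twice as many as the special nodes. For small $z,\kappa>0$,
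\begin{equation}\label{eq:patterns}
\sum_{\text{patterns}}e^{\kappa\#\text{nodes}}\,\beta^{\#\text{edge nodes}}\,(c^+)^{\#\text{ordinary}}\,z^{3\#\text{special}}\le1 .
\end{equation}
To see this, replace the last factor by a factor $z$ for each special node and each childless edge node, and drop the constraint between them. The sums over trees of bounded height are then obtained by iterating
\[
y\mapsto e^\kappa\beta\Big(z+\frac{S}{1-S}\Big),\qquad S=e^\kappa\big(c^+(2y+y^2)+z(1+y)^2\big).
\]
By \eqref{eq:subcritical} this map preserves $[0,\sqrt z]$.

Call a core cluster \emph{small} if it has at most $\log^2n$ edges.

\begin{prop}\label{prop:sparse}
There are $\eta>0$ and $0<\theta<0.01$ such that a.a.s., for all $c\in[2.7,C]$:
\begin{enumerate}
\item Every core cluster of maximum degree at most $\theta n$ is small, and has defect at most two. The small clusters cover $o(N)$ edges.
\item A cocycle which is nonzero on at most $\eta n^2$ core edges is cohomologous to one whose support in $G$ has maximum degree at most $\theta n$.
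\end{enumerate}
Moreover, the total size of the small clusters of defect two which occur during $[2.7,C]$ is bounded in probability.
\end{prop}
\begin{proof}
It is enough to treat one interval $[c^-,c^+]$, on the event of Lemma \ref{lem:link}.

(1) The third vertex of a closing face has at most $2\theta n$ choices. Take $2c^+\theta\le z^3/2$. By Lemma \ref{lem:absent} and \eqref{eq:patterns}, the expected number of clusters of maximum degree at most $\theta n$ with at least $k$ nodes is at most $2n^2e^{-\kappa k}$. So they are all small.

For small clusters, declare special every face which brings no new vertex. The expected number with $k$ nodes and defect $j$ is then at most $2n^2(O(k)/n)^je^{-\kappa k}$. Since a core cluster has $j\ge1$, this proves (1) and the last statement.

(2) Choose a cohomologous cocycle $\varphi$ whose support $U$ in $G$ is smallest. Every core face meeting $U$ has at least two edges in it. Let $Z$ be the set of vertices of $U$-degree more than $\theta n$, so that $|Z|\le2\eta n/\theta$, and suppose that $Z\ne\varnothing$.

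The core link of any $v\in Z$ has more than $\theta'n$ edges in $U$. Otherwise delete them. The function $a\mapsto\varphi(va)$ is constant on the component given by Lemma \ref{lem:link}(2), and subtracting a coboundary at $v$ decreases $|U|$.

Let $U_0$ consist of the edges of $U$ which avoid $Z$. Call a core face $vab$ with $v\in Z$ and $ab\in U_0$ a \emph{peg}. For small $\eta$, Lemma \ref{lem:link}(2) shows that there are at least $\theta'n|Z|/2$ pegs.

Fix $Z$. Explore each component of $U_0$ which carries a peg, starting from one of its pegs. The other pegs are childless special nodes with $|Z|$ choices each, and we give every peg an additional weight $e$. Each pattern which occurs has a special node. In a pattern with at most $\sqrt n$ nodes, a closing face has $O(\sqrt n)$ choices. Thus \eqref{eq:patterns} bounds the total weight of the explorations from a given peg by $O(\eta/\theta)+o(1)$.

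The first peg has at most $N|Z|$ choices, each of probability $c^+/n$. Apply Lemma \ref{lem:absent} to the union of the components, and sum over unordered families of them. The probability of having $\theta'n|Z|/2$ pegs is at most
\[
2\exp\big(n|Z|\,(O(\eta/\theta)+o(1)-\theta'/2)\big).
\]
For small $\eta$ the sum over $Z\neq\varnothing$ tends to zero.
\end{proof}

Let $U^*$ be the union of the edge sets of the small clusters of $Y_c$. Let $X\le H=H_1(Y_c)$ be the subgroup generated by the cycles of the graph $G\setminus U^*$, and let $M$ be the number of small clusters which are bands. A homomorphism on $H$ is \emph{sparse} if it is represented by a cocycle which is nonzero on at most $\eta n^2$ core edges.

\begin{cor}\label{cor:X}
A.a.s., at all times in $[2.7,C]$:
\begin{enumerate}
\item A homomorphism on $H$ is sparse if and only if it vanishes on $X$.
\item When a face is added, the new $X$ is the image of the old one.
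\item All but $o(n^3)$ triangles of the graph $E$ have their boundary class in $X$.
\item $\Tor(H/X)\cong(\Z/2)^M$.
\end{enumerate}
If $\varepsilon_n\to0$, then $M$ is a.a.s.\ constant on $[c_*-\varepsilon_n,c_*+\varepsilon_n]$, and is asymptotically Poisson with mean $\mu$.
\end{cor}
\begin{proof}
(1) A sparse homomorphism has a representative vanishing on $G\setminus U^*$, by Proposition \ref{prop:sparse}. Conversely, one that vanishes on $X$ is a coboundary on $G\setminus U^*$, and $|U^*|=o(N)$.

(2) One face adds $o(N)$ edges to $G$, by Theorem \ref{thm:LP}. By the proof of (1), a homomorphism on the new $H$ is therefore sparse exactly when its pullback to the old one is. Now use (1).

(3) For fixed $j$, only $o(N)$ edges of $E_j$ lie in $U^*$ or have an ancestor there. Every other edge of $E_j$ is homologous to a path in $G\setminus U^*$. Let $j\to\infty$.

(4) The union of two small clusters which share an edge is a core cluster of small degree, hence small. So $U^*$ splits into maximal small clusters, and these have no common faces. A small band is maximal, by the defect bound and the proof of Proposition \ref{prop:band}. Restricting cycles to $U^*$ embeds $H_1(\text{core})/X$ in the direct sum of the groups $Q(U,F)$ of these clusters. The cokernel embeds in the zeroth homology of the graph $G\setminus U^*$, and so is free. Apply Proposition \ref{prop:band}.

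For the last statement, bands of length more than $\ell_0$ are negligible as $\ell_0\to\infty$, by Proposition \ref{prop:sparse}. A band has as many vertices as faces, and any nonempty proper subset of its faces has more vertices than faces. By the method of moments, the bands of lengths $\ell\le\ell_0$ in $Y_{c_*}$ are a.a.s.\ vertex disjoint, and their numbers are asymptotically independent Poisson variables with means $c_*^\ell(2^\ell-2\ell(\ell-2))/4\ell$. A.a.s.\ none of them is completed during the interval.

In the rest of the complex, each of their edges is anchored throughout the interval with probability $\alpha(c_*)$, and otherwise is shallow throughout. These events are independent, all up to errors which vanish as $R\to\infty$. A band is a core cluster exactly when its $\ell$ rim edges are anchored and its $\ell$ inner edges are shallow. This gives \eqref{eq:mu}.
\end{proof}

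\section{Equidistribution of cocycles}\label{sec:dichotomy}

Fix an integer $s\ge2$, and put $\chi(x)=e^{2\pi ix/s}$.

\begin{thm}\label{thm:dichotomy}
Let $c=c(n)\to c_*$. A.a.s.\ the core of $Y_c$ has $e^{o(N)}$ cocycles with values in $\Z/s$, and every $\Z/s$-valued cocycle $\varphi$ of $Y_c$ satisfies one of the following:
\begin{enumerate}
\item It agrees with a coboundary on all but $o(N)$ core edges.
\item The mean of $\chi(\delta\varphi(abv))$ over the ordered triangles of the graph $E(Y_c)$ is $o(1)$.
\end{enumerate}
\end{thm}

The proof is a first moment count, in which every face pays for the value of $\varphi$ on one edge. This requires a fractional matching between faces and edges, which we build on the arboreal complex. In the rest of this section $c$ and $\alpha$ are taken at $c_*$.

\subsection{\label{sub:conduct}Conductances on the arboreal complex}

A \emph{flag} is a pair $(\tau,e)$ of a face and one of its edges. Give the flags independent weights $J$, with $\log J$ standard normal. For an integer $L$ and $x>0$, let $[x]$ be the point of the grid $\{e^{i/L}:|i|\le L^2\}$ nearest to $x$ on the logarithmic scale, and let $[0]=0$. For a face $\tau$ with edges $e_1,e_2,e_3$ and weights $J_1,J_2,J_3$, consider the equations
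\begin{equation}\label{eq:rec}
r_i=\Big(\sum_{\tau'\supset e_i,\ \tau'\ne\tau}u(\tau',e_i)\Big)^{-1}\in(0,\infty],\qquad u(\tau,e_1)=\Big[\frac{J_1}{J_2r_2+J_3r_3}\Big],
\end{equation}
and their two rotations. They are monotone in $u$. Iterating them on $\T_c$ from $u\equiv e^L$, every \emph{label} $u(\tau,e)$ decreases and stabilizes. In the limit, $r_i$ is finite exactly when $e_i$ is deep away from $\tau$.

Call $\tau$ \emph{full} if all three $r_i$ are finite, and \emph{directed} if exactly two are. The \emph{share} of a flag is
\[
w(\tau,e)=u(\tau,e)\Big/\sum_{\tau'\supset e}u(\tau',e),
\]
or zero if $u(\tau,e)=0$. The shares at an edge with a positive label sum to one. A directed face has shares $1,0,0$. For a full face $w(\tau,e_i)=u_ir_i/(1+u_ir_i)$, where $u_i=u(\tau,e_i)$. Without rounding this would be $J_ir_i/\sum_jJ_jr_j$, and the three shares would sum to one.

\begin{lem}\label{lem:tight}
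There are numbers $u_L$ such that $\log(u/u_L)$, conditioned on $u>0$, is tight as $L\to\infty$. The shares of a full face are bounded away from zero in probability, and their sum tends to one in probability.
\end{lem}
\begin{proof}
Suppose that $\log u$ is not tight around its median. Along a subsequence there are thresholds $v_L$ such that $\Prob(u>v_L)\to a^2$ with $0<a<\alpha$, and $\Prob(|\log(u/v_L)|\le K)\to0$ for each $K$. Call a label \emph{large} if it exceeds $v_L$. Outside an event of probability $o(1)$, $u(\tau,e_1)$ is large exactly when both $e_2$ and $e_3$ have a large label at another face. Hence $a=1-e^{-ca^2}$, and $a$ is the middle root.

The edges with at least two large labels have density $a-ca^2(1-a)$. Up to $o(1)$, their shares go to faces whose three edges all have a large label elsewhere. There are $ca^3/3$ such faces per edge. Their labels are far from the bottom of the grid, so their shares sum to at most $1+o(1)$. Double counting gives $a-ca^2(1-a)\le ca^3/3$, that is, $\Phi_c(a)\ge0$. But $\Phi_c(0)=0$, and $\Phi_c'(x)=2cx(1-x-e^{-cx^2})$ is negative on $(0,a)$. This contradiction proves tightness, and hence the lower bound on the shares.

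At least one end of the grid is far from $u_L$. So along subsequences the sum of the shares of a full face is either at most $1+o(1)$, or at least $1-o(1)$, in probability. By double counting its mean is $(\alpha-c\alpha^2(1-\alpha))/(c\alpha^3/3)$, which equals one at $c_*$. The sum is bounded, and so it tends to one.
\end{proof}

The \emph{type} $t$ of an edge is the multiset of its labels, and we write $t(u)$ for the multiplicity of $u$. On $\T_c$ the $t(u)$ are independent Poisson variables, with positive means $\lambda_u$ which sum to $c$. Denote this law by $\pi(t)$, the law of $r_i$ by $\rho$, and the conditional law of $(u_1,u_2,u_3)$ given $(r_1,r_2,r_3)$ in \eqref{eq:rec} by $P(u|r)$. By the Poisson property,
\begin{equation}\label{eq:flags}
\text{the mean number of flags with values $(u,r)$ at an edge is }\lambda_u\rho(r).
\end{equation}

\subsection{\label{sub:count}Counting cocycles}

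Iterate \eqref{eq:rec} $R$ times on $Y=Y_{c(n)}$, from $u\equiv e^L$, to obtain labels, types and shares. Edges of degree more than $D$ receive a special type with no flags. A face is \emph{good} if its edges have degree at most $D$ and its labels satisfy \eqref{eq:rec}. Let $E'$ be the set of edges of degree at most $D$ with a positive label.

Given a cocycle $\varphi$, apply Szemer\'edi's regularity lemma, with parameter $\varepsilon$, to the coloring of the ordered pairs by their type and (on $E'$) by $\varphi$. For $ab\in E'$, let $\nu_{ab}$ be the distribution of $\varphi$ over the pairs of the same type which go from the part of $a$ to the part of $b$. The \emph{class} of an ordered face consists of the parts of its vertices, the types of its edges, and its three labels.

From here on, $o(\cdot)$ refers to taking $n\to\infty$, and then $\varepsilon\to0$, $R\to\infty$, $D\to\infty$ and $L\to\infty$, in this order. We work on the event of Lemma \ref{lem:local}. On it, all but $o(N)$ faces are good, $E'$ differs from $E$ in $o(N)$ edges, and types have law $\pi+o(1)$ between any two parts. Furthermore, the class of a random face consists of three independent uniform parts and an independent sample from $\T_c$, up to $o(1)$ in total variation.

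\begin{prop}\label{prop:indep}
A.a.s.\ there are $e^{o(N)}$ restrictions of cocycles to $E'$, and every cocycle satisfies
\[
\sum_{abv}w(abv,ab)\,\Delta(abv)=o(N).
\]
The sum is over the good ordered faces which are full or directed. Here $\Delta(abv)$ is the total variation distance between $\nu_{bv}\otimes\nu_{va}$ and the empirical law of $(\varphi(bv),\varphi(va))$ in the class of $abv$.
\end{prop}

We first prove a weighted version of a bound of Linial and Luria \cite{LL}.

\begin{lem}\label{lem:matchings}
Suppose that each edge carries at most $D$ flags, $3k$ in total. Give a weight $O(1/n)$ to every triple of flags lying on the three edges of a triangle, and let $W$ be the total weight. The sum, over partitions of the flags into such triples, of the product of the weights is at most $\exp(W-3k+o(N))$.
\end{lem}
\begin{proof}
Give each triple $x$ an exponential clock whose rate is its weight $W_x$. Accept a triple when it rings, if its flags are still unused. A given partition $\mathcal M$ is produced with probability
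\[
\prod_{x\in\mathcal M}W_x\int_{\mathbb R_+^{\mathcal M}}\exp\Big(-\sum_yW_y\min\{t_x:x\in\mathcal M,\ x\cap y\ne\varnothing\}\Big)\,dt .
\]
The density $(1+2t)^{-3/2}$ has entropy $3$, and the minimum of three independent samples from it has mean $1$. Apply Jensen's inequality with independent $t_x$ drawn from this density, conditioned to a long bounded interval. The triples $y$ which meet fewer than three members of $\mathcal M$ have total weight $O(N/n)$. So the integral is at least $\exp(3k-W-o(N))$. The probabilities sum to at most one.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:indep}]
Fix small $\zeta,\gamma>0$. In each class, choose a set of pairs whose empirical measure exceeds its product measure by $\Delta$. Let $f$ be its indicator minus its product measure. Thus $|f|\le1$, the mean of $f$ under $\nu_{bv}\otimes\nu_{va}$ is zero, and its empirical mean is $\Delta$.

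Let $\omega$ denote the shares, divided by their sum in each face where this sum exceeds one. For a full or directed face put
\[
g(\tau)=\mathbf 1_{\delta\varphi(\tau)=0}\prod_{abv}\left(\frac{1+\gamma f(abv)}{\nu_{ab}(\varphi(ab))+\zeta}\right)^{\omega(\tau,ab)/2},
\]
where the product is over the six orderings of $\tau$. Put $g=1$ for other faces. This function has two properties.

First, if the three values of $\varphi$ are drawn independently from their laws $\nu$, then $g$ has mean at most one. Indeed, two of the values determine the third, so each of the six fractions times the indicator has mean at most one. The exponents sum to at most one, and H\"older's inequality applies.

Second, by Lemma \ref{lem:tight}, the sums $\sum_{\tau\text{ good}}\omega(\tau,e)\le1$ fall short of one by $o(N)$ in total over $e\in E'$. So a cocycle satisfies
\begin{equation}\label{eq:g}
\prod_{\tau\text{ good}}g(\tau)\ \prod_{e\in E'}\big(\nu_e(\varphi(e))+\zeta\big)\ge e^{I-o(N)},\qquad I=\tfrac12\sum_{abv}\omega\log(1+\gamma f).
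\end{equation}

Now fix the following data: the partition, the tables $\nu$ and $f$, all types, the restriction $\varphi|_{E'}$, and the flags which belong to bad faces. The types assign labelled flags to the edges, and the good faces partition all but $o(N)$ of them into $k=cN/3+o(N)$ triples. Put $p=c(n)/n$. A given labelled set of good faces occurs with probability at most
\[
e^{-cN/3+o(N)}\prod_{\tau\text{ good}}pP(u|r),
\]
since the weights $J$ of each face must produce its labels, and $Y$ has only $o(N)$ other faces. It corresponds to $e^{-o(N)}\prod_{e,u}t_e(u)!$ partitions of the flags.

Give a triple of flags the weight $pP(u|r)g/(\lambda_{u_1}\lambda_{u_2}\lambda_{u_3})$. By the triangle counting lemma, the first property of $g$, and \eqref{eq:flags}, the total weight satisfies
\[
W\le p\binom n3\sum_{u,r}P(u|r)\rho(r_1)\rho(r_2)\rho(r_3)+o(N)=cN/3+o(N).
\]
By Lemma \ref{lem:matchings}, the expectation of $\prod g(\tau)$ on the event that the data occur is at most
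\[
e^{-cN/3}\,e^{-2cN/3+o(N)}\prod_{e,u}\frac{\lambda_u^{t_e(u)}}{t_e(u)!}=e^{o(N)}\prod_e\pi(t_e).
\]
Here the products omit the edges of special type. The flags of bad faces affect these bounds only by $e^{o(N)}$, because their proportion decays superexponentially in $D$ once $R\to\infty$.

Multiply by $\prod_e(\nu_e(\varphi(e))+\zeta)$ and sum over the data. The values of $\varphi$ contribute at most $(1+s\zeta)^N$, the types at most one, and everything else $e^{o(N)}$. By \eqref{eq:g} and Markov's inequality, a.a.s.
\[
\sum_{\varphi|_{E'}}e^{I}\le e^{s\zeta N+o(N)} .
\]
The same argument with $\gamma=0$ gives the first claim, as $\zeta$ is arbitrary. For the second, use $I\ge\frac\gamma2\sum\omega\Delta-O(\gamma^2N)$ and $\omega\ge w/3$, take $\zeta=\gamma^2$, and let $\gamma\to0$.
\end{proof}

\subsection{Proof of the dichotomy}

\begin{proof}[Proof of Theorem \ref{thm:dichotomy}]
Cocycles of the core extend to $Y$, and all but $o(N)$ core edges lie in $E'$. So their number is $e^{o(N)}$. For the dichotomy it suffices to treat one cocycle $\varphi$, chosen as an arbitrary function of $Y$ before the weights $J$ are sampled.

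Let $b_e$ be the mean of $\chi$ under $\nu_e$. By Proposition \ref{prop:indep} and Lemma \ref{lem:tight}, in the classes of all but $o(N)$ full faces, each of the three pairs of values has nearly the product law. The three values sum to zero, so $|b_{e_1}|=|b_{e_2}||b_{e_3}|+o(1)$, and likewise for the two rotations. Therefore
\begin{equation}\label{eq:01}
|b_{e_1}|,|b_{e_2}|,|b_{e_3}|\text{ are all }o(1),\text{ or all }1-o(1).
\end{equation}
In the latter case the three laws $\nu$ are nearly point masses.

We next remove the dependence on the labels. The \emph{shape} of an edge consists of its degree and its number of positive labels. It does not depend on $J$. Group the oriented edges with at least two positive labels into \emph{bins}, according to their two parts and their shape. We claim that, apart from bins covering $o(N)$ edges, each bin is either \emph{flat}, meaning that $b_e=o(1)$ on almost all of it, or \emph{rigid}, meaning that $\varphi$ is constant on almost all of it.

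Let $p_e$ be the law of the type of $e$ given $Y$. Apply Azuma's inequality to the weights $J$, as in Lemma \ref{lem:local}. Simultaneously for all pairs of vertex sets, the number of edges between them with $\varphi(e)=x$ and type $t$ is within $o(N)$ of the sum of $p_e(t)$ over those with $\varphi(e)=x$.

The positive labels of an edge with an arboreal neighborhood have the form $[u_Le^{x_i+y_i}]$. The $x_i$ are independent standard normal variables, coming from the weights of its own flags. The $y_i$ are independent of these, and are tight uniformly in $L$ by Lemma \ref{lem:tight}. Bounded shifts of a Gaussian vector are uniformly absolutely continuous with respect to each other. Hence, after discarding an arbitrarily small proportion of the edges, a set of types whose frequency in a bin is bounded below has $p_e$-measure bounded below for \emph{every} remaining edge of the bin.

If a bin is not flat, \eqref{eq:01} provides such a set of types, on which $\nu$ is nearly concentrated at a single value $x$. Only an $o(1)$ proportion of the bin has a type in this set and a value different from $x$. So only an $o(1)$ proportion has a value different from $x$, and the bin is rigid. This proves the claim.

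The three vertices of a random full face lie in independent uniform parts, and its three shapes are independent and identically distributed. By \eqref{eq:01}, the bins of two of its edges are of the same kind with probability $1-o(1)$. These bins share only one part. So the kind of a bin is nearly a function of its first part alone, and also of its second part alone. It is therefore nearly constant.

Suppose that almost all bins are rigid. Their values sum to zero around almost all triples of parts and shapes. Thus the value is nearly a function $\psi(i,j)$ of the two parts. For a typical fixed part $l$ we have $\psi(i,j)=\psi(i,l)-\psi(j,l)$ for almost all $i,j$. This is alternative (1).

Suppose that almost all bins are flat. It remains to treat the edges with exactly one positive label. Such an edge $e_1$ has share one in a directed face. By Proposition \ref{prop:indep}, $|b_{e_1}|$ is at most the average of $|b_{e_2}|$ over the corresponding faces, with an error $o(1)$ on average. Pass to a subsequence, and let $\sigma_j$ be the limiting mean of $|b_e|$ over the edges of degree $j$ with one positive label. Given the degree of $e_1$, the edge $e_2$ has exactly one positive label with probability $c\alpha(1-\alpha)<\frac12$. Hence $\sup_j\sigma_j\le\frac12\sup_j\sigma_j$, and all $\sigma_j$ vanish. So $b_e=o(1)$ on almost all of $E'$, and the triangle counting lemma gives alternative (2).
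\end{proof}

\section{The torsion burst}\label{sec:burst}

\subsection{The first large cycle}

For a prime $q$, let $b_q(m)$ be $\dim H_2(Y(m);\F_q)$ minus the number of tetrahedron boundaries in $Y(m)$. Let $T_q$ be the first $m$ with $b_q(m)>0$.

By \cite[Theorem 4.1]{ALLM} there is $\delta>0$ such that a.a.s.\ $Y(n^2)$ has the following property: every nonempty set of at most $\delta n^2$ faces which covers no edge exactly once contains the boundary of a tetrahedron. A.a.s.\ these boundaries are also vertex disjoint. Call a complex with these two properties \emph{tame}. Subcomplexes of a tame complex are tame. As long as the process is tame $b_q$ is nondecreasing, and so a.a.s.\ $T_q\le T$.

\begin{lem}\label{lem:hold}
For each $i\ge1$, the expected number of $m\le n^2$ for which $Y(m)$ is tame and $b_q(m)=i$ is at most $2/\delta$. A.a.s.\ both $T_q$ and $T$ equal $(c_*+o(1))n^2/6$.
\end{lem}
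\begin{proof}
Suppose that $Y(m)$ is tame and $b_q(m)=i$. Subtracting multiples of tetrahedra from a suitable cycle, we get a nonzero cycle whose support contains no tetrahedron boundary. It has more than $\delta n^2$ faces, and at most $n$ of them lie in tetrahedra. Deleting any of the others decreases $b_q$. Given $Y(m)$, its last face is uniformly distributed, so $b_q(m-1)=i-1$ with probability at least $\delta/2$. The step from $i-1$ to $i$ occurs at most once, which gives the first claim.

By Theorems \ref{thm:LP} and \ref{thm:dichotomy} and the Euler characteristic of the core, $b_q=o(N)$ at time $c_*$. The first claim then shows that $b_q$ was positive for only $o(N)$ steps before this time. At time $c_*+\varepsilon$ the core has $\Omega(N)$ more faces than edges, so $T$ has passed.
\end{proof}

\subsection{The law of the burst}

Fix a finite set $\mathcal P$ of primes containing $2$, and let $\Z_{\mathcal P}=\prod_{q\in\mathcal P}\Z_q$, where $\Z_q$ denotes the $q$-adic integers. Put $\Gamma=\Tor H_1(Y(T-1))$, and let $\xi\in\Gamma$ be the boundary class of the $T$-th face.

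\begin{prop}\label{prop:law}
The groups $\Gamma_q$, $q\in\mathcal P$, have the joint limit law described in Theorem \ref{thm:main}. The order of $\xi$ tends to infinity in probability.
\end{prop}
\begin{proof}
Choose $\varepsilon_n\to0$ so slowly that $T$ and all $T_q$ fall a.a.s.\ in the middle half of the window $[c_*-\varepsilon_n,c_*+\varepsilon_n]$. The graphs $G$ and $E$ change by $o(N)$ edges during the window. Apply Theorem \ref{thm:dichotomy} at its start. By Corollary \ref{cor:X}(1), the following holds a.a.s.\ throughout the window:
\begin{itemize}
\item[($*$)] A character of $H$ of bounded order which is nontrivial on $X$ has mean $o(1)$ on the boundaries of the triangles of $E$.
\end{itemize}

Consider boundedly many steps following a stopping time in the window. With probability $1-o(1)$, each new face is of one of two kinds. With probability $\alpha^3+o(1)$ it is \emph{active}: a uniform triangle of $E$, whose boundary lies in $X$. Otherwise it has a shallow edge, and stays outside the core. Faces of the second kind affect neither the torsion nor the $2$-cycles. With probability $1-o(1)$ no new face completes a tetrahedron.

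Let $A$ be large, and let $m_A$ be the first step in the window at which $\rank X\le A$. The first $A+1$ active faces after $m_A$ create a rational cycle. So a.a.s.\ $m_A$ is not the start of the window. By Corollary \ref{cor:X}(2), the rank drops by at most one in each step, and so it equals $A$ at $m_A$.

We claim that $m_A<T_q$, except with a probability which vanishes as $A\to\infty$. Otherwise $\rank X\ge A$ at step $T_q$, and we may assume that $M\le\sqrt A$. During the next $\sqrt A$ steps, the image of $X$ in $H/qH$ has dimension at least $A-2\sqrt A$, by Corollary \ref{cor:X}(4). Average ($*$) over the characters of $H/qH$. This shows that a new face has trivial boundary in $H/qH$ with probability at most $q^{-A+2\sqrt A}+o(1)$. With probability at least one half, $b_q$ therefore stays equal to one for $\sqrt A$ steps. By Lemma \ref{lem:hold} and Markov's inequality, the event we started from has probability $O(A^{-1/2})$.

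Suppose then that $m_A<T_q$ for all $q\in\mathcal P$. At step $m_A$ the boundary matrix has the same rank over $\F_q$ as over $\mathbb Q$, so $H\otimes\Z_{\mathcal P}$ is free. Its submodule $X\otimes\Z_{\mathcal P}$ is free of rank $A$. By Corollary \ref{cor:X}(4), its inclusion in its saturation has the matrix $D_M$ in suitable bases.

For every $s$ composed of primes in $\mathcal P$, a character of $X/sX$ therefore extends to a character of $H$ of order dividing $2s$. By ($*$), the boundaries $\xi_1,\ldots,\xi_{A+1}$ of the next active faces, oriented at random, converge to independent Haar elements of $\Z_{\mathcal P}^A$. This holds conditionally on the past, and in particular on $M$.

The first $A$ of them are linearly independent with probability $1-o(1)$. Hence the last one arrives at step $T$, and
\[
\Gamma\otimes\Z_{\mathcal P}\cong\coker(D_M\Xi),\qquad\Xi=(\xi_1,\ldots,\xi_A).
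\]
The cokernel is a locally constant function of a nonsingular matrix, and the components of a Haar matrix at different primes are independent. For odd $q$ the matrix $D_M$ is invertible over $\Z_q$, and the cokernel of a Haar matrix tends to the law \eqref{eq:CL} as $A\to\infty$ \cite{FW}.

For $q=2$, the variable $M$ is asymptotically Poisson$(\mu)$ by Corollary \ref{cor:X}. For large $n$, the law of $\Gamma_2$ is close in total variation to that of $\coker(D_M\Xi)$, with an error which vanishes as $A\to\infty$. So the latter laws form a Cauchy sequence, and the law of $\Gamma_2$ tends to their limit. The cokernel is trivial exactly when $M=0$ and $\Xi$ is invertible.

Finally, in the limit an odd prime $q$ divides the order of $\xi$ if $\Gamma_q\cong\Z/q$ and $\xi_{A+1}$ generates it. These events are independent, and each has probability at least $1/(2q)$. Since $\sum1/q$ diverges and $\mathcal P$ is arbitrary, the order of $\xi$ tends to infinity.
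\end{proof}

\subsection{The burst is the maximum}

\begin{proof}[Proof of Theorem \ref{thm:main}]
It remains to show that a.a.s.\ $LT(n)\cong\Gamma$. Before step $T$, each new face either completes a tetrahedron or has a boundary of infinite order. So the earlier torsion groups all embed in $\Gamma$.

For $m\ge T$ let $\Gamma_{(m)}$ be the image of $\Gamma$ in $H_1(Y(m))$. Its order is at most $|\Gamma|$ divided by the order of $\xi$. By Proposition \ref{prop:law}, it suffices to show that the index of $\Gamma_{(m)}$ in $\Tor H_1(Y(m))$ is bounded in probability, uniformly in $m$.

We have seen that $X$ is a.a.s.\ finite at step $T-1$. By Corollary \ref{cor:X}(2), $X\le\Gamma_{(m)}$ up to any fixed time $C$. The index is then at most $2^M$, and the maximum of $M$ over these times is bounded in probability by Proposition \ref{prop:sparse}.

Now let $C$ be large. Every edge of $E(Y_{2.7})$ lies in at least $0.71n$ triangles of this graph which are missing at time $2.7$. It joins the core when one of them arrives. By Azuma's inequality, $G(Y_C)$ therefore has minimum degree at least $0.85n$ a.a.s. Apply Proposition \ref{prop:sparse}(2) at time $C$. It shows that at all later times, the quotient map $H_1\to H_1/\Gamma_{(m)}$ is represented by a cocycle whose whole support $U$ has maximum degree at most $0.16n$.

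No face has exactly one edge in $U$. So $U$ and the faces meeting it split into clusters. The cycles avoiding $U$ have their classes in $\Gamma_{(m)}$, and the quotient of $H_1$ by these classes embeds in the direct sum of the groups of the clusters. By Proposition \ref{prop:band}, the index is one unless some cluster has defect at least two.

Consider the times in $[k,k+1]$, for $C\le k\le10\log n+1$. A cluster with $u$ edges forces at least $un/2$ triangles to be absent from $Y_k$. It has a spanning tree with fewer than $u$ faces. So the expected number of such clusters is at most $n^2(Kke^{-k/2})^u$, where $K$ is an absolute constant. A.a.s.\ all of them therefore have $u\le\log n$, and $U$ is empty from time $10\log n+1$ on.

A cluster of defect $j$ has at most $u+j$ faces, and at most $u^2$. The expected number of these is at most $n^2(Kku^4/n)^j(Kke^{-k/2})^u$. The sum over $j\ge2$, $u\le\log n$ and $k\ge C$ is $O(\sum_{k\ge C}k^3e^{-k/2})$, which vanishes as $C\to\infty$.
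\end{proof}

\section{Open Questions}

\begin{enumerate}
\item Theorem \ref{thm:main} concerns fixed primes. How is $LT(n)_q$ distributed when $q$ grows with $n$? The conjectures of \cite{KLNP} on the groups just before and after the maximum involve all primes at once, and would require such control.
\item What is the analogue in dimension $d\ge3$? Cones over bands are then abundant, and clusters of larger defect appear. Which primes occur in the groups of these clusters, and does the Cohen--Lenstra law hold at all the others?
\item Is there a version of Theorem \ref{thm:dichotomy} for uniform or determinantal hypertrees?
\end{enumerate}

\end{document}
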